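\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\coker}{coker}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
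\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{construction}[thm]{Construction}

\begin{document}
\title{The congruence subgroup problem for cocompact unitary lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an anisotropic special unitary group of real rank at least two, attached to a central simple algebra of degree at least three over a CM field. We prove that all its arithmetic subgroups are congruence subgroups if and only if its group of rational points satisfies the Margulis--Platonov conjecture. The algebra is allowed to be a division algebra. For hermitian forms in three variables this proves Serre's congruence subgroup conjecture with no hypothesis. The main step is an Eichler--Shimura congruence relation for arbitrary finite \'etale covers of unitary Shimura varieties of higher rank.
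\end{abstract}

\tableofcontents

\section{Introduction}

In this article we study the finite quotients of cocompact lattices in products of groups $\SU(a,b)$, by reducing the corresponding covers of Shimura varieties modulo $p$.

Let $E$ be a CM field with maximal totally real subfield $F$. Let $B$ be a central simple $E$-algebra of degree $n\ge 3$, with an involution $\dagger$ inducing complex conjugation on $E$, and put $G:=\SU(B,\dagger)$. For each real place $v$ of $F$, write $G(F_v)\cong\SU(a_v,n-a_v)$ with $a_v\le n/2$. We assume throughout that
\[
G \text{ is anisotropic over } F,\qquad\text{and}\qquad \sum_v a_v\ge 2 .
\]
The sum is the real rank. By Margulis' arithmeticity theorem (\cite{Mar}), every cocompact irreducible lattice of higher rank in a product of groups $\SU(a,b)$ with $a+b\ge3$ comes, up to commensurability, from such a $G$.

Serre conjectured that the congruence kernel of a simply connected simple group of higher rank is finite (\cite{Ser}). After the split case (\cite{BMS}, \cite{Mat}), this was proved for isotropic groups by Raghunathan (\cite{Rag1}, \cite{Rag2}). Kneser, Rapinchuk and Tomanov treated many anisotropic groups, among them the special unitary groups of hermitian forms in at least four variables. We refer to \cite[Chapter 9]{PlR} and \cite{PRsurvey} for these results. The arguments rely on unipotent elements or on large semisimple subgroups. If $B$ is a division algebra, then $G$ may have neither, and we know of no previous example in which the conjecture was decided.

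On the other hand, more is known for $S$-arithmetic groups when $S$ is infinite. Prasad and Rapinchuk showed that the $S$-congruence kernel is trivial when $S$ contains a suitable Chebotarev set (\cite{PR}, recalled in Theorem \ref{thmPR}). This is the closest earlier result to ours. Our aim is to pass from such an infinite set $S$ to the set of archimedean places.

\subsection{The congruence kernel}

Let $\mathscr A$ be the finite set of non-archimedean places at which $G$ is anisotropic. The Margulis--Platonov conjecture for $G$ is the following statement about the abstract group $G(F)$.
\begin{itemize}
\item[(MP)] Every non-central normal subgroup of $G(F)$ is the preimage of an open normal subgroup of $\prod_{v\in\mathscr A}G(F_v)$.
\end{itemize}
It is the customary standing hypothesis in the congruence subgroup problem, and it is assumed in \cite{PR}.

\begin{thm}[\S\ref{subsecEnd}]\label{thmMain}
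Every arithmetic subgroup of $G(F)$ contains a principal congruence subgroup if and only if $G$ satisfies \textup{(MP)}.
\end{thm}

When $B$ is a matrix algebra, (MP) is a theorem of Borovoi and Chernousov (see \cite[Chapter 9]{PlR}). We obtain in particular the case of three variables, which the methods recalled above leave out.

\begin{cor}\label{corSU3}
Let $h$ be an anisotropic hermitian form in three variables over $E$, indefinite at two or more real places of $F$. Then the congruence kernel of $\SU(h)$ is trivial.
\end{cor}

\begin{rmk}
We do not prove (MP). For a general algebra $B$, the triviality of the congruence kernel is therefore conditional on it. The hypothesis enters only through Theorem \ref{thmPR}, and the two theorems below are unconditional.
\end{rmk}

\subsection{Extension of finite quotients}

Let $M\subset\CC$ be the Galois closure of $E$ over $\QQ$. Theorem \ref{thmMain} is deduced from the following result.

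\begin{thm}[Theorem \ref{thmExtend}]\label{thmExtendIntro}
Let $\Gamma\subset G(F)$ be a congruence subgroup of small level \textup{(\S\ref{subsecNotation})}, and let $\rho:\Gamma\to\Phi$ be a homomorphism to a finite group. There is a set $P$, consisting of all but finitely many of the primes that split completely in $M$, such that $\rho$ extends to the group obtained from $\Gamma$ by inverting all primes in $P$.
\end{thm}

\subsection{A congruence relation for finite covers}

Let $p$ be a large prime that splits completely in $M$. Let $X$ and $X_I$ be the special fibres of a Shimura variety for $G$, at hyperspecial and at Iwahori level. A prime $\p\mid p$ of $F$ gives a Hecke correspondence $\pi_0,\pi_\p:X_I\rightrightarrows X$ and a partial Frobenius $\varphi:X\to X$.

\begin{thm}[Theorem \ref{thmCongruence}]
Suppose that $\p$ corresponds to a real place $v$ for which $a_v$ is maximal. Then for every finite group $\Phi$ and every $\Phi$-torsor $Y\to X$, there is an isomorphism $\pi_\p^*Y\cong\pi_0^*\varphi^*Y$ over $X_I$.
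\end{thm}

The maps $\pi_\p$ and $\varphi\pi_0$ are equal on a closed subset of $X_I$, and we have to extend the resulting isomorphism. A Lefschetz theorem reduces this to the Kottwitz--Rapoport strata of dimension one, and only one of these strata is not contained in that subset. Higher rank provides a surface along which the isomorphism can be carried to the missing curve.

\begin{rmk}
The idea of relating finite covers to $p$-arithmetic groups through the congruence relation goes back to Ihara's work on curves (\cite{Iha}). Descending through affine strata to a connected union of curves is the method of Oort (\cite{Oort}), used at Iwahori level by G\"ortz and Yu (\cite{GY}). The sections in \S\ref{subsecHasse} are generalized Hasse invariants in the spirit of \cite{Box} and \cite{GK}. The projective lines in \S\ref{subsecCaseA} are modelled on the families of Moret-Bailly (\cite{MB}).
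\end{rmk}

\subsection{Organization of the paper}

Section \ref{secPrelim} contains the geometry of $X_I$ that does not depend on the rank. Section \ref{secCongruence} proves the congruence relation and lifts it to characteristic zero. Section \ref{secGroups} is group-theoretic, and proves Theorems \ref{thmExtendIntro} and \ref{thmMain}.

\subsection{Notation}\label{subsecNotation}

We write $G(\mA_f)$ for the points of $G$ over the finite ad\`eles of $F$, and $G_p:=G(F\otimes\QQ_p)$. A superscript indicates that the corresponding primes are omitted. By strong approximation, $G(F)$ is dense in $G(\mA_f)$.

Fix an odd prime $\ell$ and a $\ZZ_\ell$-lattice in $B\otimes\QQ_\ell$. An adelic compact open subgroup is \emph{small} if it preserves this lattice and acts trivially on it modulo $\ell$. Small subgroups are neat. A prime $p\ne\ell$ is \emph{good} if $p>2n+1$, $p$ splits completely in $M$, and $B$ is split at all primes above $p$.

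We put $k:=\overline{\FF}_p$. Frobenius and Verschiebung are denoted by $\sF$ and $\sV$, and Dieudonn\'e modules are contravariant. Locally closed subsets of $k$-schemes carry the reduced structure.

\section{Preliminaries on the special fibre}\label{secPrelim}

In this section $p$ is a good prime. Subsections \ref{subsecSetup} and \ref{subsecKR} recall standard facts on the moduli spaces and their stratification. In Subsection \ref{subsecHasse} we show that the strata are affine, and in Subsection \ref{subsecLefschetz} we deduce a Lefschetz theorem.

\subsection{Set-up}\label{subsecSetup}

Fix an isomorphism $\iota$ of $\CC$ with an algebraic closure of $W(k)[1/p]$. It matches the real places of $F$ with the primes $\q\mid p$ of $F$, and we write $a_\q$ accordingly.

The group $\mathbf G$ of unitary similitudes of $(B,\dagger)$ with rational multiplier comes from a PEL datum for the algebra $B^{op}$ acting on $B$ (\cite[\S I.7]{HT}). Let $K^p\subset G(\mA_f^p)$ be small. Choose a small subgroup $\mathbf U\subset\mathbf G(\mA_f^p)$, normalized by $K^p$, with $\mathbf U\cap G(\mA_f^p)\subset K^p$. Then $\mathbf K^p:=K^p\mathbf U$ is small and meets $G(\mA_f^p)$ in $K^p$.

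Let $\mX/W(k)$ be Kottwitz's moduli space of polarized abelian schemes $A$ with $B^{op}$-action and $\mathbf K^p$-level structure, up to prime-to-$p$ isogeny (\cite[\S5]{Kot}). It is smooth and is defined over $\ZZ_p$. It is projective because $G$ is anisotropic (Morita's conjecture, see \cite{Mad}), and its Hodge line bundle is ample (\cite{Lan}).

\begin{notation}
For each $\q$, choose a prime $\mathfrak Q$ of $E$ above it. By Morita equivalence $A[\mathfrak Q^\infty]=H_\q^n$, where $H_\q$ is a $p$-divisible group of height $n$. The part of $A[p^\infty]$ at the conjugate prime is the dual of $A[\mathfrak Q^\infty]$. We choose $\mathfrak Q$ so that $H_\q$ has dimension $a_\q$. This also identifies $G(F_\q)$ with $\SL_n(\QQ_p)$.
\end{notation}

\begin{construction}\label{consModify}
Let $A\in\mX(S)$, and let $H_\q\to H'$ be an isogeny. Changing $A$ by this isogeny at $\mathfrak Q$, and by the inverse of its dual at the conjugate prime, gives a point $A'\in\mX(S)$. It has $H'$ in place of $H_\q$, and the same groups at the other primes. It comes with a quasi-isogeny $A\to A'$ that respects all the structures.

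Let $X:=\mX_k$. Applying this to the Frobenius isogeny $H_\p\to H_\p^{(p)}$ defines the \emph{partial Frobenius} $\varphi:X\to X$ at $\p$. It is defined over $\FF_p$.
\end{construction}

\begin{dfn}
Let $\mX_I\to\mX$ be the projective morphism classifying, for every $\q$, a chain of isogenies of degree $p$
\[
H_\q=H_{\q,0}\to H_{\q,1}\to\cdots\to H_{\q,n}=H_\q
\]
with composite $p$. We extend the chains periodically to all indices in $\ZZ$, and put $X_I:=\mX_{I,k}$. Let $\pi_0:\mX_I\to\mX$ be the projection. Let $\pi_\p:\mX_I\to\mX$ be obtained by applying Construction \ref{consModify} to $H_{\p,0}\to H_{\p,a_\p}$.
\end{dfn}

\begin{notation}
We drop $\q$ from the notation when it is fixed. On $X_I$, let $\mE_i$ be the value of the Dieudonn\'e crystal of $H_i$, a vector bundle of rank $n$. It contains the Hodge bundle $\omega_i$, of rank $a$, and the image $\mC_i$ of $\sF$, of rank $n-a$. The maps $\sF$ and $\sV$ give isomorphisms, functorial in $H_i$,
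\begin{equation}\label{eqZip}
(\mE_i/\omega_i)^{(p)}\cong\mC_i,\qquad \mE_i/\mC_i\cong\omega_i^{(p)} .
\end{equation}
The chain $(\mE_i)$ is locally the reduction of the standard lattice chain (\cite[Chapter 3]{RZ}). Thus $L_i:=\coker(\mE_{i+1}\to\mE_i)$ is a line bundle, and $L_{i+n}=L_i$. The images $\mE_i^j$ of $\mE_j$ in $\mE_i$, for $i\le j\le i+n$, form a full flag with graded pieces $L_j$. Moreover $\ker(\mE_{i+1}\to\mE_i)=\mE_{i+1}^{i+n}\cong L_i$.
\end{notation}

\subsection{Kottwitz--Rapoport strata}\label{subsecKR}

At a point of $X_I(k)$, the Dieudonn\'e modules $D_i$ of the $H_i$ form a decreasing chain of lattices with $D_{i+n}=pD_i$. So do the $\sF D_i$. By the Bruhat decomposition, there are vectors $e_j$ with $e_{j+n}=pe_j$, and a unique permutation $w$ of $\ZZ$ with $w(j+n)=w(j)+n$, such that
\[
D_i=\langle e_j:j\ge i\rangle,\qquad \sF D_i=\langle e_{w(j)}:j\ge i\rangle .
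\]
Since $pD_i\subset\sF D_i\subset D_i$, we have $j\le w(j)\le j+n$. We obtain a tuple $w=(w_\q)_\q$ of elements of the extended affine Weyl group of $\mathrm{GL}_n$. Let $S_w\subset X_I$ be the locus where this tuple equals $w$.

We recall the following consequence of Grothendieck--Messing theory.

\begin{thm}[{\cite[Chapter 3]{RZ}, \cite{Gor}; see also \cite{Hai}}]\label{thmLocalModel}
\'Etale locally, $X_I$ with the subsets $S_w$ is isomorphic to a union of Schubert varieties in a product of affine flag varieties, with its Schubert cells. In particular, a non-empty $S_w$ is smooth of pure dimension the length of $w$, and its boundary is contained in the union of the $S_{w'}$ with $w'<w$.
\end{thm}

The references use the relative position of $\sV D_\bullet$, which is $j\mapsto w^{-1}(j)+n$. This relabelling preserves the length and the Bruhat order.

\begin{notation}\label{notTau}
The element of length zero is $\tau=(\tau_\q)$, where $\tau_\q(j)=j+a_\q$. Let $s_{\q,i}$, for $i\in\ZZ/n$, be the simple reflection at $\q$ exchanging $i-1$ and $i$. The elements of length one are of the form $\tau s_{\q,i}$. If $w_\q=\tau_\q$, then $\sF D_j=D_{j+a}$ for all $j$. If $w_\q=\tau_\q s_{\q,i}$, this equality holds exactly for $j\not\equiv i \pmod n$.
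\end{notation}

\subsection{Hasse invariants}\label{subsecHasse}

Let $\lambda_{\q,i}$ be the class of $\det\omega_{\q,i}$. In this subsection all first Chern classes are taken modulo numerical equivalence, with rational coefficients.

\begin{prop}\label{propAffine}
\textup{(1)} Every stratum $S_w$ is affine.

\textup{(2)} Let $T\to X_I$ be a map from a connected smooth projective curve. If $w_\q$ is constant on $T$, then $\lambda_{\q,i}$ has degree zero on $T$ for all $i$.
\end{prop}

The proof is given at the end of this subsection.

\begin{lem}\label{lemClasses}
\textup{(1)} We have $c_1(\mE_i)=0$ and $c_1(\mC_i)=-p\lambda_i$.

\textup{(2)} We have $(1-p)\,c_1(L_i)=p(\lambda_i-\lambda_{i+1})$.

\textup{(3)} The class $\lambda:=\sum_\q\sum_{i=0}^{n-1}\lambda_{\q,i}$ is ample on $X_I$.
\end{lem}

\begin{proof}
By (\ref{eqZip}) we have $c_1(\mE_i)=p\,c_1(\mE_i)$, and (1) follows.

For (2), pull back to a connected smooth projective curve, and put $N:=\coker(\omega_{i+1}\to\omega_i)$. By (\ref{eqZip}),
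\[
\coker(\sF:L_i^{(p)}\to L_i)=\mE_i/(\mC_i+\mE_i^{i+1})\cong N^{(p)} .
\]
Suppose that $\sF$ is non-zero on $L_i$. Then $N$ is torsion, of length $\deg\omega_i-\deg\omega_{i+1}$, and $N^{(p)}$ has length $(1-p)\deg L_i$. This gives the formula. Suppose now that $\sF$ is zero on $L_i$. Then $N$ is a line bundle of degree $\deg L_i/p$. The kernel of $\omega_{i+1}\to\omega_i$ is then a line subbundle of $\mE_{i+1}$, so it equals $\ker(\mE_{i+1}\to\mE_i)\cong L_i$. Hence $\deg\omega_i-\deg\omega_{i+1}=\deg L_i/p-\deg L_i$, as required.

For (3), let $A_i$ be the abelian scheme that has $H_{\q,i}$ at every $\q$. The map $(A_0,\dots,A_{n-1}):X_I\to X^n$ is proper. It contracts no curve, because a quasi-isogeny between constant abelian schemes over a connected curve is constant. So it is finite. By (1), the Hodge bundles of $H_{\q,i}$ and of its dual have the same first Chern class. The Hodge line bundle of $A_i$ therefore has class $2n\sum_\q\lambda_{\q,i}$, and $2n\lambda$ is ample.
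\end{proof}

\begin{construction}\label{consHasse}
Fix $w$ and $\q$, and put $J_i:=\{w_\q(j):j\ge i\}\cap[i,i+n)$. On $S_w$, this is the set of $j$ for which $\mC_i\cap\mE_i^j\ne\mC_i\cap\mE_i^{j+1}$. By semicontinuity, at every point of the closure $\overline{S}_w$ we have
\begin{equation}\label{eqSchubert}
\dim(\mC_i\cap\mE_i^j)\ge\#\{j'\in J_i:j'\ge j\}\qquad(i\le j<i+n).
\end{equation}
A local splitting of the flag $\mE_i^\bullet$ gives a projection $\mC_i\to\bigoplus_{j\in J_i}L_j$. Consider its determinant at a point of $\overline S_w$. If one of the inequalities (\ref{eqSchubert}) is strict, the determinant is zero. If all are equalities, it is the isomorphism induced by the graded pieces of the flag. In both cases it does not depend on the splitting. As $\overline S_w$ is reduced, we obtain a global section
\[
h_{\q,i}\in H^0(\overline S_w,\mN_{\q,i}),\qquad \mN_{\q,i}:=(\det\mC_i)^{-1}\otimes\bigotimes_{j\in J_i}L_j .
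\]
The sets $J_i$ determine $w_\q$, since $\{w_\q(j):j\ge i\}=J_i\cup[i+n,\infty)$. So the sections $h_{\q,0},\dots,h_{\q,n-1}$ are all non-zero exactly at those points of $\overline S_w$ whose invariant at $\q$ is $w_\q$.
\end{construction}

\begin{proof}[Proof of Proposition \ref{propAffine}]
By Lemma \ref{lemClasses},
\begin{equation}\label{eqN}
\frac1p\,c_1(\mN_{\q,i})=\lambda_{\q,i}-\frac1{p-1}\sum_{j\in J_i}(\lambda_{\q,j}-\lambda_{\q,j+1}).
\end{equation}
For fixed $\q$, the right hand sides are obtained from the $\lambda_{\q,i}$ by an $n\times n$ matrix $1-R/(p-1)$, where $R$ has entries in $\{0,\pm1\}$. The transpose of $R/(p-1)$ has norm at most $n/(p-1)<1/2$ for the supremum norm. So the matrix is invertible. Moreover, the row vector $m$ solving $m(1-R/(p-1))=(1,\dots,1)$ satisfies $|m_i-1|<1$ for all $i$.

We thus find positive rational numbers $m_{\q,i}$ with $\sum m_{\q,i}\,c_1(\mN_{\q,i})=p\lambda$. After clearing denominators, $\prod h_{\q,i}^{m_{\q,i}}$ is a section of an ample line bundle on $\overline S_w$, and its non-vanishing locus is $S_w$. This proves (1).

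For (2), let $S_w$ contain the image of the generic point of $T$. The sections $h_{\q,i}$ do not vanish on $T$, so all the $\mN_{\q,i}$ have degree zero there. We conclude by inverting (\ref{eqN}).
\end{proof}

\subsection{A Lefschetz theorem}\label{subsecLefschetz}

\begin{dfn}
A closed subset $Z$ of a proper $k$-scheme $T$ is \emph{Lefschetz} if, for every connected finite \'etale $T'\to T$, the preimage of $Z$ in $T'$ is non-empty and connected.
\end{dfn}

A section of a finite \'etale cover is an open and closed subset of degree one. Hence, if $Z$ is Lefschetz, every section over $Z$ of a finite \'etale cover of $T$ extends uniquely to $T$.

\begin{prop}\label{propLefschetz}
The union $X_I^{\le1}$ of the strata of dimension at most one is Lefschetz in $X_I$.
\end{prop}

\begin{proof}
Remove the other strata one at a time, in order of decreasing dimension. By Theorem \ref{thmLocalModel} and Proposition \ref{propAffine}, it is enough to prove the following: if $T$ is proper and $U\subset T$ is open, affine and smooth of pure dimension at least two, then $T\setminus U$ is Lefschetz.

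These hypotheses pass to finite \'etale covers. So we may assume that $T$ is connected, and we must show that $T\setminus U$ is non-empty and connected. Each connected component $U_\alpha$ of $U$ is irreducible. The complement of a non-empty affine open subset in an irreducible complete variety of dimension at least two is non-empty and connected (\cite[II.6.2]{Har}). This applies to the boundary of $U_\alpha$. If $T\setminus U$ were the disjoint union of two non-empty closed sets, we could add each $U_\alpha$ to the one containing its boundary. This would disconnect $T$.
\end{proof}

\section{The congruence relation}\label{secCongruence}

We keep the notation of Section \ref{secPrelim}, and let $\p\mid p$ be such that $a:=a_\p$ is maximal. Since the real rank is at least two, one of the following holds:
\begin{itemize}
\item[(A)] $a\ge2$, and hence $n-a\ge2$;
\item[(B)] $a=1$, and there is a prime $\p'\ne\p$ above $p$ with $a_{\p'}=1$.
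\end{itemize}
Subsection \ref{subsecReduction} states the congruence relation and reduces it to a curve. Subsections \ref{subsecCaseA} and \ref{subsecCaseB} treat the two cases. Subsection \ref{subsecCharZero} passes to characteristic zero.

\subsection{Reduction to a curve}\label{subsecReduction}

\begin{thm}\label{thmCongruence}
Let $\Phi$ be a finite group and $Y\to X$ a $\Phi$-torsor. Then the torsors $\pi_\p^*Y$ and $\pi_0^*\varphi^*Y$ on $X_I$ are isomorphic.
\end{thm}

Let $\mathscr I\to X_I$ be the finite \'etale scheme of isomorphisms between the two torsors. Let $X_\Fr\subset X_I$ be the closed subset where $\sF D_{\p,0}=D_{\p,a}$. The maps $\pi_\p$ and $\varphi\pi_0$ agree on $X_\Fr$, so the identity is a section of $\mathscr I$ there. Put
\[
s:=s_{\p,0},\qquad Z:=S_{\tau s}\cup S_\tau .
\]
By Notation \ref{notTau}, we have $X_I^{\le1}\subset X_\Fr\cup Z$ and $X_\Fr\cap Z=S_\tau$.

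\begin{prop}\label{propCurve}
There is a section of $\mathscr I$ over $Z$ which is the identity over $S_\tau$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmCongruence}, given Proposition \ref{propCurve}]
The sections over the closed sets $X_\Fr$ and $Z$ agree on their intersection, so they glue. The restriction of the result to $X_I^{\le1}$ extends to $X_I$ by Proposition \ref{propLefschetz}.
\end{proof}

\subsection{A factor of higher rank}\label{subsecCaseA}

\begin{proof}[Proof of Proposition \ref{propCurve} in case \textup{(A)}]
We work over $Z$ and at the prime $\p$. There $\sF D_j=D_{j+a}$ for all $j\not\equiv0$. Since $Z$ is reduced, the cases $j=\pm1$ identify the isogeny $H_{a-1}\to H_{a+1}$ with $H_{-1}^{(p)}\to H_1^{(p)}$. Let $\mG$ be its kernel, which has order $p^2$. At every point,
\[
\sF D_{a-1}=D_{2a-1}\subset D_{a+1},\qquad
\sV D_{a-1}=\sV\sF D_{-1}=D_{n-1}\subset D_{a+1}.
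\]
The first relation uses $a\ge2$, and the second uses $n-a\ge2$. So $\mG$ is killed by $\sF$ and $\sV$. It is therefore the height one group attached to the rank two vector bundle $\Lie\mG$ with zero $p$-operation. Its subgroups of order $p$ correspond to the line subbundles of $\Lie\mG$ (\cite[VII$_{\mathrm A}$, \S7]{SGA3}).

Let $r:\PP\to Z$ be the $\PP^1$-bundle of these subgroups, and $\mG'$ the universal one. Applying Construction \ref{consModify} to $H_0\to H_{a-1}/\mG'$ gives a map $g:\PP\to X$. The subgroups
\[
\ker(H_{a-1}\to H_a),\qquad \ker(H_{-1}^{(p)}\to H_0^{(p)})
\]
define sections $\sigma_1,\sigma_2$ of $r$. We have $g\sigma_1=\pi_\p$ and $g\sigma_2=\varphi\pi_0$ on $Z$, and $\sigma_1=\sigma_2$ on $S_\tau$.

The fibres of $r$ are simply connected. Hence $g^*Y\cong r^*Y_Z$ for a torsor $Y_Z$ on $Z$ (\cite[X.1.4]{SGA1}). The composite
\[
\sigma_1^*g^*Y\cong Y_Z\cong\sigma_2^*g^*Y
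\]
is the identity wherever $\sigma_1=\sigma_2$, so it is the required section.
\end{proof}

\subsection{Two factors of rank one}\label{subsecCaseB}

We now assume (B), and put $s':=s_{\p',0}$. Consider the closed subsets
\[
Z':=S_{\tau s'}\cup S_\tau,\qquad \Sigma:=S_{\tau ss'}\cup Z\cup Z' .
\]
Note that $Z'\subset X_\Fr$. The Schubert variety of $\tau ss'$ is $\PP^1\times\PP^1$, and that of $\tau s'$ is a line in it. By Theorem \ref{thmLocalModel}, $\Sigma$ is a smooth projective surface in which $S_{\tau ss'}$ is dense, and $Z'$ is a smooth curve. Both may be disconnected.

\begin{lem}\label{lemSlopes}
Let $\q\in\{\p,\p'\}$, and consider a point of $X_I(k)$. If $w_\q=\tau_\q$, then the isocrystal of $H_\q$ is simple. If $w_\q=\tau_\q s_{\q,0}$, then its slope zero part has rank one.
\end{lem}

\begin{proof}
In the first case $\sF^nD_0=pD_0$, so the isocrystal has rank $n$ and slope $1/n$. In the second case $\sF$ is zero on $D_i/D_{i+1}$ for $i\not\equiv0$. It is bijective on $D_0/D_1$, because $\sF D_0$ and $D_1$ are distinct submodules of colength one in $D_0$. So $\sF$ has stable rank one on $D_0/pD_0$.
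\end{proof}

The next lemma is where we use that $E$ is a field, that is, that the lattices are irreducible.

\begin{lem}\label{lemNoCurve}
The surface $\Sigma\setminus Z'$ contains no complete curve.
\end{lem}

\begin{proof}
Suppose that $T\to\Sigma\setminus Z'=S_{\tau ss'}\cup S_{\tau s}$ is a non-constant map from a connected smooth projective curve. Both strata are affine, so $T$ meets both. Choose $x\in T(k)$ above $S_{\tau s}$ and $y\in T(k)$ above $S_{\tau ss'}$. Let $f:T\to X$ be the composite with $\pi_0$.

We first construct an endomorphism. On $T$ we have $w_\p=\tau_\p s$, so $\lambda_{\p,0}$ has degree zero by Proposition \ref{propAffine} (2). Pull-back by $\varphi$ multiplies $\lambda_{\p,0}$ by $p$, and fixes $\lambda_{\q,0}$ for $\q\ne\p$. Hence the maps $\varphi^jf$, for $j\ge0$, all have the same degree with respect to the ample Hodge line bundle. They are also defined over one finite field, so only finitely many of them are distinct. Thus $\varphi^{j+m}f=\varphi^jf$ for some $j\ge0$ and $m>0$.

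Let $A/T$ be the abelian scheme classified by $\varphi^jf$. It is isogenous to the one classified by $f$, so Lemma \ref{lemSlopes} describes its isocrystals. By Construction \ref{consModify}, it has a $B^{op}$-linear self-quasi-isogeny $\psi$ with
\begin{equation}\label{eqPsi}
\psi D=\sF^mD
\end{equation}
at every point of $T$, where $D$ is the Dieudonn\'e module of $H_\p(A)$.

We claim that $\psi\in E$. Let $\mathfrak P'$ be the chosen prime above $\p'$, so that $E_{\mathfrak P'}=\QQ_p$, and put $\mathscr R:=E[\psi]\otimes_EE_{\mathfrak P'}$. The maps $\End(A/T)\to\End(A_x)$ and $\End(A_x)\otimes\ZZ_p\to\End(A_x[p^\infty])$ are injective. So $\mathscr R$ acts faithfully on the isocrystal of $H_{\p'}$ at $x$. This isocrystal is simple, so $\mathscr R$ is a field. The field $\mathscr R$ also acts on the slope zero part of the isocrystal of $H_{\p'}$ at $y$, whose endomorphism ring is $\QQ_p$. Hence $\mathscr R=\QQ_p$, which proves the claim.

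Now (\ref{eqPsi}) reads $\sF^mD=p^cD$ for some integer $c$, so $H_\p$ is isoclinic at every point of $T$. But it has height $n>1$ and a slope zero part of rank one. This is a contradiction.
\end{proof}

\begin{lem}\label{lemSurface}
The curve $Z'$ is Lefschetz in $\Sigma$.
\end{lem}

\begin{proof}
Let $\widetilde\Sigma\to\Sigma$ be connected and finite \'etale. Let $Z_1,\dots,Z_t$ be the connected components of the preimage of $Z'$. They are smooth irreducible curves. By Lemma \ref{lemNoCurve}, their complement contains no complete curve. In particular $t\ge1$.

Apply Construction \ref{consHasse} with $w=\tau ss'$. The divisor of $\prod_ih_{\p,i}$ on $\widetilde\Sigma$ is $\sum_jm_jZ_j$ with all $m_j>0$. By (\ref{eqN}), its class is a combination of the $\lambda_{\p,i}$. These have degree zero on each $Z_j$ by Proposition \ref{propAffine} (2). As the $Z_j$ are disjoint, it follows that $Z_j^2=0$ for all $j$.

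Suppose that $t\ge2$. By the Hodge index theorem, $Z_1$ and $Z_2$ are numerically proportional. Over $\overline{\FF}_p$, a numerically trivial line bundle is torsion. So $Z_1$ and $Z_2$ have linearly equivalent positive multiples. These define a surjective morphism $\widetilde\Sigma\to\PP^1$ which contracts every $Z_j$. A general fibre is then a complete curve disjoint from all the $Z_j$, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propCurve} in case \textup{(B)}]
The identity section of $\mathscr I$ over $Z'$ extends to $\Sigma$ by Lemma \ref{lemSurface}. Restrict it to $Z$.
\end{proof}

\subsection{Characteristic zero}\label{subsecCharZero}

\begin{notation}\label{notDelta}
Let $\Delta:=G(F)\cap K^p$, a dense subgroup of $G_p$. For an open subgroup $U\subset G_p$, put $\Delta_U:=\Delta\cap U$. For a tuple $\Lambda=(\Lambda_\q)_\q$ of lattices in $\QQ_p^n$, let $K_\Lambda\subset G_p$ be its stabilizer. The groups $K_\Lambda$ are the maximal compact subgroups of $G_p$.
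\end{notation}

\begin{cor}\label{corStep}
Let $\Lambda,\Lambda'$ agree away from $\p$, and suppose that $p\Lambda'_\p\subset\Lambda_\p\subset\Lambda'_\p$ with $[\Lambda'_\p:\Lambda_\p]=p^a$. Let $I\subset K_\Lambda\cap K_{\Lambda'}$ be an Iwahori subgroup of $G_p$, and let $\Phi$ be a finite group of order prime to $p$. Then every homomorphism $\Delta_{K_{\Lambda'}}\to\Phi$ agrees on $\Delta_I$ with a homomorphism $\Delta_{K_\Lambda}\to\Phi$.
\end{cor}

\begin{proof}
Let $\mathscr D$ be the symmetric domain of $G$. An element of $\mathbf G(\QQ)$ which has positive multiplier and lies in a small compact subgroup has multiplier $1$. Its reduced norm is a unit of $E$ of absolute value one at every archimedean place, hence a root of unity, hence $1$. So this element lies in $G(F)$.

Consequently, the complex uniformization (\cite[\S8]{Kot}) attaches to the lattice chains fixed by $I$ a connected component $\Delta_I\backslash\mathscr D$ of $\mX_I(\CC)$. The maps $\pi_0$ and $\pi_\p$ restrict to the natural coverings of the components $\Delta_{K_\Lambda}\backslash\mathscr D$ and $\Delta_{K_{\Lambda'}}\backslash\mathscr D$ of $\mX(\CC)$.

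The given homomorphism defines a $\Phi$-torsor on $\Delta_{K_{\Lambda'}}\backslash\mathscr D$. We take the trivial torsor on the other components. As $\mX$ is smooth and proper and $p\nmid|\Phi|$, this torsor comes from a torsor $\mathcal Y$ on $\mX$ (\cite[X.3.9]{SGA1}). Finite \'etale covers of a proper $W(k)$-scheme are equivalent to those of its special fibre (\cite[X.2.1]{SGA1}). So $\varphi^*\mathcal Y_k$ lifts to a torsor $\mathcal Y'$ on $\mX$, and the isomorphism of Theorem \ref{thmCongruence} lifts to an isomorphism $\pi_\p^*\mathcal Y\cong\pi_0^*\mathcal Y'$ on $\mX_I$. A suitable conjugate of the monodromy of $\mathcal Y'$ on $\Delta_{K_\Lambda}\backslash\mathscr D$ has the required property.
\end{proof}

\begin{rmk}\label{rmkAllPrimes}
The group $\Delta$ does not depend on $\iota$. By changing $\iota$, we can match any prime $\p\mid p$ with a real place for which $a_v$ is maximal. Corollary \ref{corStep} therefore holds for \emph{every} $\p\mid p$, for suitable identifications $G(F_\q)\cong\SL_n(\QQ_p)$ and some $a$ with $0<a<n$.
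\end{rmk}

\section{Finite quotients of arithmetic groups}\label{secGroups}

In Subsection \ref{subsecOnePrime} we use Corollary \ref{corStep} to invert one prime, and in Subsection \ref{subsecManyPrimes} we invert infinitely many. Subsection \ref{subsecEnd} completes the proof of Theorem \ref{thmMain}.

\subsection{Inverting one prime}\label{subsecOnePrime}

Let $p$ be good, let $K^p$ be small, and let $\Phi$ be a finite group of order prime to $p$. We use Notation \ref{notDelta}.

\begin{prop}\label{propOnePrime}
Let $U_0\subset G_p$ be a maximal compact subgroup. Every homomorphism $\Delta_{U_0}\to\Phi$ extends uniquely to $\Delta$.
\end{prop}

We call two homomorphisms, defined on $\Delta_U$ and $\Delta_{U'}$, \emph{equivalent} if they agree on $\Delta_{U''}$ for some open subgroup $U''\subset U\cap U'$.

\begin{lem}\label{lemUnique}
Let $U$ be $G_p$ or a maximal compact subgroup. The kernel of any homomorphism $\Delta_U\to\Phi$ is dense in $U$. Two equivalent homomorphisms $\Delta_U\to\Phi$ are equal.
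\end{lem}

\begin{proof}
The closure of the kernel is a normal subgroup of $U$ whose index divides $|\Phi|$. As $U$ is generated by pro-$p$ subgroups, the closure is $U$. Apply this to a pair of homomorphisms, viewed as one map to $\Phi^2$. We find that $\Delta_U$ is generated by their common kernel together with any $\Delta_{U''}$.
\end{proof}

\begin{lem}\label{lemMove}
Let $U$ be a maximal compact subgroup and $g\in G_p$. Every homomorphism $\Delta_U\to\Phi$ is equivalent to a homomorphism $\Delta_{gUg^{-1}}\to\Phi$.
\end{lem}

\begin{proof}
We may assume that $g\in G(F_\p)$ for one prime $\p$, and use Remark \ref{rmkAllPrimes}. Write $U=K_\Lambda$, and choose a basis $(b_i)$ of $\Lambda_\p$ adapted to $g\Lambda_\p$. The homothety classes of the lattices $\bigoplus p^{x_i}\ZZ_pb_i$ are indexed by $x\in\ZZ^n/\ZZ(1,\dots,1)$. The class of $g\Lambda_\p$ is represented by a vector with sum zero.

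Corollary \ref{corStep} allows us to pass from $x$ to $x+\epsilon$, for any vector $\epsilon$ with $a$ entries equal to $1$ and the others equal to $0$. The class of $-\epsilon$ is the sum of the other $n-1$ cyclic shifts of $\epsilon$. So the monoid generated by these steps is a group. Since $0<a<n$, it contains all differences of two standard basis vectors, and hence all vectors with sum zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propOnePrime}]
Uniqueness is Lemma \ref{lemUnique}. The lattice $\Delta_{U_0}$ is finitely generated, so it has only finitely many homomorphisms to $\Phi$. Let $\rho:\Delta_{U_0}\twoheadrightarrow\Psi$ be their product, where $\Psi$ denotes its image. The order of $\Psi$ is prime to $p$, and it suffices to extend $\rho$.

\emph{Step (A): a finite extension of $G_p$.} By Lemma \ref{lemMove}, each $\Delta$-conjugate of a component of $\rho$ is equivalent to a component of $\rho$. So the subgroups $\ker\rho\cap\Delta_U$, for $U\subset U_0$ open, form a basis of neighbourhoods of $1$ for a group topology on $\Delta$. The open subgroup $\Delta_{U_0}$ is precompact, so the completion $\widehat\Delta$ is a locally profinite group. It has a natural surjection $\pi:\widehat\Delta\to G_p$.

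The group $\pi^{-1}(U_0)$ is the closure of $\Delta_{U_0}$ in $U_0\times\Psi$. By Lemma \ref{lemUnique} it is the whole product. In particular $\ker\pi=\Psi$. More generally, let $U$ be a maximal compact subgroup such that $\rho$ is equivalent to a homomorphism $\rho_U:\Delta_U\to\Psi$. Then
\[
\pi^{-1}(U)=s_U(U)\times\Psi
\]
for a section $s_U$, and the projection to $\Psi$ is the continuous extension of $\rho_U$. The factor $s_U(U)$ is the smallest open normal subgroup of $\pi^{-1}(U)$ of index prime to $p$. So the sections $s_U$ are compatible with conjugation in $\widehat\Delta$.

Let $N\subset\widehat\Delta$ be the subgroup generated by the conjugates of $s_{U_0}(U_0)$. It is normal and centralizes $\Psi$. It maps onto $G_p$, because the conjugates of $U_0$ generate $G_p$. Thus $N\to G_p$ is a central extension.

\emph{Step (B): the extension splits over each factor.} Fix $\p\mid p$. Choose the identification of Remark \ref{rmkAllPrimes} so that the $\p$-component of $U_0$ is $\SL_n(\ZZ_p)$. For $x,y\in\QQ_p^\times$, let $c(x,y)$ be the commutator of lifts to $N$ of
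\[
\mathrm{diag}(x,x^{-1},1,\dots,1)\qquad\text{and}\qquad\mathrm{diag}(y,1,y^{-1},1,\dots,1).
\]
Then $c$ is a Steinberg symbol, and the extension splits over $\SL_n(\QQ_p)$ if $c$ is trivial (\cite[\S7]{Ste}, \cite[\S\S8--9]{Mil}).

Let $h\in\SL_n(\QQ_p)$ and $u\in\SL_n(\ZZ_p)$ be diagonal. The proof of Lemma \ref{lemMove} joins $U_0$ to $hU_0h^{-1}$ by steps between lattices that are diagonal in the standard basis. For each step, from $U$ to $U'$ say, we can choose the Iwahori subgroup $I$ of Corollary \ref{corStep} to contain $u$. Then $\rho_U=\rho_{U'}$ on $\Delta_I$, so $s_U(u)=s_{U'}(u)$. If $\tilde h\in N$ lifts $h$, we get
\[
s_{U_0}(u)=s_{hU_0h^{-1}}(u)=\tilde h\,s_{U_0}(u)\,\tilde h^{-1}.
\]
Hence $c(x,y)=1$ whenever $x$ or $y$ is a unit. Since $c$ is bimultiplicative and $c(p,p)=c(-1,p)$, the symbol $c$ is trivial.

\emph{Step (C): conclusion.} The splittings over two different factors commute with each other, since their commutator is a bimultiplicative map from perfect groups to an abelian group. We obtain a splitting $s:G_p\to N$. For a conjugate $U$ of $U_0$, the sections $s|_U$ and $s_U$ differ by a homomorphism from the perfect group $U$ to an abelian group, so they are equal. Therefore $N=s(G_p)$ and $\widehat\Delta=N\times\Psi$. The projection $\Delta\to\Psi$ extends $\rho$.
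\end{proof}

\subsection{Inverting infinitely many primes}\label{subsecManyPrimes}

\begin{thm}\label{thmExtend}
Let $K\subset G(\mA_f)$ be small, let $\Gamma:=G(F)\cap K$, and let $\rho:\Gamma\to\Phi$ be a homomorphism to a finite group. Let $P$ be a set of good primes not dividing $|\Phi|$, such that $K=K^P\times\prod_{p\in P}K_p$ with each $K_p$ maximal compact. Then $\rho$ extends to $\Gamma^P:=G(F)\cap K^P$.
\end{thm}

For given $K$ and $\Phi$, one can take for $P$ all but finitely many good primes. This gives Theorem \ref{thmExtendIntro}.

\begin{proof}
The group $\Gamma^P$ is the union of the groups $\Gamma^Q$ for finite $Q\subset P$. So it is enough to extend a homomorphism $\rho:\Gamma^Q\to\Phi$ to $\Gamma':=\Gamma^{Q\cup\{p\}}$, for $p\in P\setminus Q$.

Let $U$ run over the compact open subgroups of $G_Q:=\prod_{q\in Q}G_q$. Apply Proposition \ref{propOnePrime} to the small level $K^{Q\cup\{p\}}\times U$. The restriction of $\rho$ to $\Gamma^Q\cap U$ extends uniquely to a homomorphism $\rho_U:\Gamma'\cap U\to\Phi$. By uniqueness, the $\rho_U$ are compatible with shrinking $U$, and
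\begin{equation}\label{eqConj}
\rho_{\delta U\delta^{-1}}(\delta x\delta^{-1})=\rho(\delta)\rho_U(x)\rho(\delta)^{-1}\qquad(\delta\in\Gamma^Q,\ x\in\Gamma'\cap U).
\end{equation}

As $\Gamma^Q$ is dense in $G_Q$, every $\gamma\in\Gamma'$ can be written as $\delta x$ with $\delta\in\Gamma^Q$ and $x\in\Gamma'\cap U$. Put $\rho'(\gamma):=\rho(\delta)\rho_U(x)$. This does not depend on $\delta$, since $\rho=\rho_U$ on $\Gamma^Q\cap U$. It does not depend on $U$ either, by the compatibility with shrinking.

Let $\gamma,\gamma'\in\Gamma'$. First write $\gamma'=\delta'x'$ with $x'\in U$, and then write $\gamma=\delta x$ with $x\in\delta'U\delta'^{-1}$. We have $\gamma\gamma'=\delta\delta'\cdot(\delta'^{-1}x\delta')x'$. Now (\ref{eqConj}) gives $\rho'(\gamma\gamma')=\rho'(\gamma)\rho'(\gamma')$.
\end{proof}

\subsection{The congruence subgroup property}\label{subsecEnd}

We recall the theorem of Prasad and Rapinchuk for our group $G$. Note that $E$ is the smallest extension of $F$ over which $G$ becomes an inner form of a split group.

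\begin{thm}[{\cite[Theorem B]{PR}}]\label{thmPR}
Assume \textup{(MP)}. Let $M'/F$ be a finite Galois extension, and let $\sigma\in\Gal(M'/F)$ be trivial on $M'\cap E$. Let $S$ be a set of places of $F$, disjoint from $\mathscr A$, which contains the archimedean places and all but finitely many of the places whose Frobenius is conjugate to $\sigma$. Then the $S$-congruence kernel of $G$ is trivial. That is, every $S$-arithmetic subgroup of $G(F)$ contains a principal $S$-congruence subgroup.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmMain}]
Assume (MP). Every arithmetic subgroup contains the kernel of a homomorphism $\rho:\Gamma\to\Phi$ as in Theorem \ref{thmExtend}. Extend $\rho$ to $\Gamma^P$, where $P$ contains all but finitely many good primes. Let $S$ consist of the archimedean places of $F$ and the places above $P$. It is disjoint from $\mathscr A$, and $\Gamma^P$ is $S$-arithmetic.

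We check that Theorem \ref{thmPR} applies to $S$. Choose an odd prime $q\equiv1\pmod{[F:\QQ]!}$ which is unramified in $M$, and put $M':=M(\zeta_q)$. Let $\sigma\in\Gal(M'/M)\cong(\ZZ/q)^\times$ be a generator. Suppose that a place $v$ of $F$, above a prime $p$ unramified in $M'$, has Frobenius $\sigma$. Its norm $p^f$ is then a primitive root modulo $q$. As $f$ divides $q-1$, this forces $f=1$. Since $v$ splits completely in $M$, and $M$ is Galois over $\QQ$, the prime $p$ splits completely in $M$. So all but finitely many such $v$ lie in $S$.

By Theorem \ref{thmPR}, the kernel of the extension of $\rho$ contains $G(F)\cap K'$ for some open subgroup $K'\subset K^P$. Hence $\ker\rho$ contains the congruence subgroup $\Gamma\cap K'$.

The converse is standard. Assume that every arithmetic subgroup contains a principal congruence subgroup, and let $N$ be a non-central normal subgroup of $G(F)$. It has finite index by a theorem of Margulis (see \cite[Chapter 9]{PlR}). So it contains a congruence subgroup, and $N=G(F)\cap\overline N$, where the closure $\overline N$ is an open normal subgroup of finite index in $G(\mA_f)$. For a finite place $v\notin\mathscr A$, the group $G(F_v)$ is generated by unipotent subgroups, so it has no proper subgroup of finite index (\cite[Chapter 7]{PlR}). Thus $\overline N$ contains all these factors, and it is the preimage of an open normal subgroup of $\prod_{v\in\mathscr A}G(F_v)$.
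\end{proof}

\begin{thebibliography}{99}
\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem{Box} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard University, 2015.
\bibitem{GK} W. Goldring and J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).
\bibitem{Gor} U. G\"ortz, \emph{On the flatness of models of certain Shimura varieties of PEL-type}, Math. Ann. 321 (2001).
\bibitem{GY} U. G\"ortz and C.-F. Yu, \emph{The supersingular locus in Siegel modular varieties with Iwahori level structure}, Math. Ann. 353 (2012).
\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.
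\bibitem{SGA3} M. Demazure and A. Grothendieck, \emph{Sch\'emas en groupes I (SGA 3)}, Lecture Notes in Math. 151, Springer, 1970.
\bibitem{Hai} T. Haines, \emph{Introduction to Shimura varieties with bad reduction of parahoric type}, Clay Math. Proc. 4 (2005).
\bibitem{HT} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.
\bibitem{Har} R. Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.
\bibitem{Iha} Y. Ihara, \emph{Congruence relations and fundamental groups}, J. Algebra 75 (1982).
\bibitem{Kot} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).
\bibitem{Lan} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, London Math. Soc. Monographs 36, 2013.
\bibitem{Mad} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
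\bibitem{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{Mat} H. Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ec. Norm. Sup\'er. 2 (1969).
\bibitem{Mil} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Ann. of Math. Studies 72, 1971.
\bibitem{MB} L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\PP^1$, II}, Ast\'erisque 86 (1981).
\bibitem{Oort} F. Oort, \emph{A stratification of a moduli space of abelian varieties}, in Moduli of abelian varieties, Progr. Math. 195, 2001.
\bibitem{PlR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{PRsurvey} G. Prasad and A. Rapinchuk, \emph{Developments on the congruence subgroup problem after the work of Milnor, Bass and Serre}, in Collected papers of John Milnor V, Amer. Math. Soc., 2010.
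\bibitem{PR} G. Prasad and A. Rapinchuk, \emph{On the congruence kernel for simple algebraic groups}, Proc. Steklov Inst. Math. 292 (2016).
\bibitem{Rag1} M. S. Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. IH\'ES 46 (1976).
\bibitem{Rag2} M. S. Raghunathan, \emph{On the congruence subgroup problem, II}, Invent. Math. 85 (1986).
\bibitem{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.
\bibitem{Ser} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $SL_2$}, Ann. of Math. 92 (1970).
\bibitem{Ste} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.
\end{thebibliography}

\end{document}
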